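\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\title{Variation of stable birational types over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of any characteristic which is not algebraic over a finite field, and let $d\geq 4$ and $n\geq 2$. We show that, for every variety $Y$, the smooth hypersurfaces of degree $d$ in $\PP^{n+1}_k$ which are not geometrically stably birational to $Y$ are Zariski dense. In particular, such hypersurfaces over $\Q$ have infinitely many stable birational types over $\overline\Q$, which answers a question of Schreieder. It also follows that very general hypersurfaces of degree at least four have no decomposition of the diagonal in characteristic two.
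\end{abstract}

\maketitle

\section{Introduction}

The specialization method of Voisin \cite{Voi15}, extended by Colliot-Th\'el\`ene--Pirutka \cite{CTP} and Schreieder \cite{Sch19a}, has by now nearly settled the stable rationality problem for very general hypersurfaces. Over an uncountable algebraically closed field of characteristic different from two, a very general hypersurface of degree $d$ and any positive dimension has no decomposition of the diagonal. This is due to Hotchkiss \cite{Hot} for $d\geq 5$, and to B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4$.

A finer problem is how the stable birational type changes with the hypersurface. After work of Shinder \cite{Shi} in characteristic zero, Schreieder \cite[Theorem 1.1]{Sch19b} proved the following over any uncountable algebraically closed field: if a smooth projective variety $Y$ has no decomposition of the diagonal, then a very general hypersurface of given degree and dimension is not stably birational to $Y$. Over a field such as $\overline\Q$, the countably many exceptional subsets in a statement of this kind might contain every hypersurface. For degrees at least four, we remove both the uncountability of the field and the hypothesis on $Y$.

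\begin{theorem}\label{thm:main}
Let $k$ be a field which is not algebraic over a finite field, and let $\Omega\supset k$ be algebraically closed. Let $d\geq 4$ and $n\geq 2$, and let $Y$ be any variety over $\Omega$.

Then there is a Zariski dense set of smooth hypersurfaces $X\subset \PP^{n+1}_k$ of degree $d$ such that $X_\Omega$ is not stably birational to $Y$ and has no decomposition of the diagonal.
\end{theorem}

For $k=\Q$, the set we find consists of all smooth members of an explicit congruence class modulo a prime power, so it has positive density. Projective space can also be replaced by any smooth projective variety of dimension at least three with a rational point, see Theorem \ref{thm:ambient}.

In \cite[Theorem 5.2]{Sch19b}, pairs of stably irrational Fano hypersurfaces of different stable birational types are constructed over $\Q(t)$ and $\F_p(s,t)$. Question 6.3 of that paper asks whether the smooth Fano hypersurfaces over $\Q$ of a given degree and dimension all become stably birational over $\overline\Q$. The answer is negative whenever the degree is at least four.

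\begin{corollary}\label{cor:Q}
Let $d\geq 4$ and $n\geq 2$, and let $k=\Q$ or $k=\F_p(s)$. There is a Zariski dense sequence of smooth hypersurfaces of degree $d$ in $\PP^{n+1}_k$ which over $\overline k$ are stably irrational and pairwise not stably birational.

Moreover, there is an $\varepsilon>0$ such that, for all large $H$, the smooth hypersurfaces with integer coefficients of absolute value at most $H$ have at least $H^\varepsilon$ stable birational types over $\overline\Q$.
\end{corollary}

Over uncountable fields we obtain the following.

\begin{corollary}\label{cor:vg}
Let $k$ be an uncountable algebraically closed field of any characteristic, and let $d\geq 4$ and $n\geq 2$. A very general hypersurface of degree $d$ in $\PP^{n+1}_k$ has no decomposition of the diagonal, and it is not stably birational to any variety fixed in advance.
\end{corollary}

Outside characteristic two, this also follows by combining \cite{BBPZ}, \cite{Hot} and \cite{Sch19b}. In characteristic two, it replaces the bound $d\geq\log_2(n)+3$ of \cite{Sch21} and \cite[Corollary 1.4]{Sch19b} by $d\geq 4$.

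We prove Theorem \ref{thm:main} by showing that the stable birational type can detect bad reduction. Over any discretely valued field, we exhibit an open set of hypersurfaces none of which is stably birational to a variety with good reduction, even after extending the field. Since a fixed smooth projective variety has good reduction at almost all primes, the theorem follows. The obstruction is a symbol in Milnor K-theory modulo two, which we evaluate only on the points of an isolated region of $X$. In contrast with the usual specialization method, the resulting class on the special fibre is ramified, and its ramification is what rules out good reduction. One discrete valuation suffices, and no transcendental parameters, resolutions or alterations are needed.

The equations build on earlier constructions. The use of Pfister forms goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. Adding a square and a suitable monomial to a subform of a Pfister form is Schreieder's idea \cite{Sch19a}, and he used relations in Milnor K-theory in \cite{Sch21}. The device of producing such a form from products of $2\times 2$ minors, rescaled by a hierarchy of weights, is taken from \cite[Section 4]{BBPZ}. We use a sparse variant of it, which treats all dimensions at once. Reduction modulo primes was used to find stably irrational hypersurfaces over number fields in \cite{CTP,Tot,Sch19a}.

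In a different direction, Voisin \cite{Voi26} has shown that very general members of several families of complex Fano threefolds are determined by their stable birational type. We prove no Torelli theorem of this kind. Our results also leave out cubics and the field $\overline\F_p$, see Section \ref{sec:questions}.

\section{Notations}

Varieties are integral and separated. A proper $K$-variety $X$ has a \emph{decomposition of the diagonal} if the class of its generic point in $\CH_0(X_{K(X)})$ comes from $\CH_0(X)$. For smooth projective varieties this is a stable birational invariant.

We call $X$ a \emph{retract} of $Y$ if there are rational maps $X\dashrightarrow Y\dashrightarrow X$ whose composition is defined and is the identity. If $X$ and $Y$ are stably birational over an infinite field, then $X$ is a retract of $Y\times\PP^e$ for some $e$. Indeed, restrict a birational map $X\times \PP^{e'}\dashrightarrow Y\times\PP^e$ to a general slice $X\times\{\mathrm{pt}\}$.

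A variety has \emph{good reduction} over a discrete valuation ring $R$ if it is the generic fibre of a smooth projective $R$-scheme.

For a field $E$ we put $\K_*(E)=K^M_*(E)/2$, which is a commutative ring. A discrete valuation $w$ on $E$, with maximal ideal $\m_w$ and residue field $\kappa(w)$, has a residue map $\partial_w:\K_*(E)\to\K_{*-1}(\kappa(w))$. This map is unchanged by completion, and it factors through the quotient
$$
\K_*(E,w):=\K_*(E)\big/\big(\{u\}\mid u\in 1+\m_w\big).
$$
We write $N$ for norm maps. Besides the projection formula, we use the following standard facts, see \cite[Chapter 7]{GS} for the first two and \cite[Proposition 1]{Kat} or \cite[\S 49]{EKM} for the third.

\begin{enumerate}
\item[(K1)] Let $A$ be an excellent discrete valuation ring with valuation $v$ and fraction field $L$, and let $E/L$ be finite. Then $\partial_v\circ N_{E/L}=\sum_{w|v}N_{\kappa(w)/\kappa(v)}\circ\partial_w$.
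\item[(K2)] On a regular proper curve over a field $F$, the sum $\sum_qN_{\kappa(q)/F}\circ\partial_q$ over all closed points is zero. A class in $\K_*(F(z))$ without residues on $\A^1_F$ comes from $\K_*(F)$.
\item[(K3)] Let $q$ be a point of codimension two on a normal integral excellent scheme. For a prime divisor $V\ni q$, put $\partial_{V,q}=\sum_{q'}N_{\kappa(q')/\kappa(q)}\circ\partial_{q'}$, where $q'$ runs through the points above $q$ on the normalization of $V$. Then $\sum_{V\ni q}\partial_{V,q}\circ\partial_V=0$.
\end{enumerate}

\section{Symbols and zero-cycles over valued fields}

\subsection{Weighted sums of squares}

For elements $z_1,\dots,z_m$ of a field and $I\subset\{1,\dots,m\}$, put $z_I=\prod_{i\in I}z_i$. The next lemma is a version for valued fields of the fact that an isotropic Pfister form has trivial symbol, cf.\ \cite{EL,Sch21}. It holds in every characteristic.

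\begin{lemma}\label{lem:pfister}
Let $w$ be a discrete valuation on a field $E$, and let $z_1,\dots,z_m\in E^*$. Assume that $\{-z_1,\dots,-z_m\}\neq 0$ in $\K_m(E,w)$. Then for all $c_I\in E$,
$$
w\Big(\sum_Iz_Ic_I^2\Big)=\min_Iw(z_Ic_I^2).
$$
\end{lemma}

\begin{proof}
Put $\alpha_j=\{-z_1,\dots,-z_j\}\in\K_j(E,w)$, which is nonzero for $0\leq j\leq m$. Consider $b=\sum_{I\subset\{1,\dots,j\}}z_Ic_I^2$, where not all $c_I$ vanish. We show by induction on $j$ that $b$ has the stated valuation and that $\alpha_j\{b\}=0$. The case $j=0$ is clear.

Write $b=b_1+z_jb_2$, where $b_1$ and $b_2$ are sums over subsets of $\{1,\dots,j-1\}$. If all coefficients of $b_1$ or all coefficients of $b_2$ vanish, the claim follows by induction and from $\{-z_j,z_j\}=0$. Otherwise $b_1,b_2\neq 0$ and $\alpha_{j-1}\{b_1\}=\alpha_{j-1}\{b_2\}=0$. With $\theta=-z_jb_2/b_1$, this gives $\alpha_j=\alpha_{j-1}\{\theta\}$. Since $\alpha_j\neq 0$, we have $\theta\notin 1+\m_w$. Hence $b=b_1(1-\theta)$ has valuation $\min(w(b_1),w(z_jb_2))$. Finally,
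$$
\alpha_j\{b\}=\alpha_{j-1}\{\theta,b_1\}+\alpha_{j-1}\{\theta,1-\theta\}=0.\qedhere
$$
\end{proof}

\subsection{Isolated symbols}

Let $R$ be a discrete valuation ring with uniformizer $\varpi$ and fraction field $K$, and let $X$ be a projective $K$-variety. Fix an affine open subset $U\subset X$, generators $g_1,\dots,g_l$ of the $K$-algebra $\mathcal O(U)$, and units $b_1,\dots,b_m\in\mathcal O(U)^*$. For $x\in U(E)$, put
$$
\alpha(x)=\{b_1(x),\dots,b_m(x)\}\in\K_m(E).
$$

\begin{definition}
Let $x\in X(E)$, and let $w$ be a discrete valuation on $E$ whose valuation ring dominates $R$. The point $x$ is \emph{bounded} at $w$ if $x\in U(E)$ and $w(g_j(x))\geq 0$ for all $j$. It is \emph{small} at $w$ if all these inequalities are strict. The symbol $\alpha$ is \emph{isolated} if $\alpha(x)=0$ in $\K_m(E,w)$ whenever $x$ is bounded but not small at $w$.
\end{definition}

Assume from now on that $\alpha$ is isolated. Let $A$ be an excellent discrete valuation ring dominating $R$, with fraction field $L$ and residue field $F$. For a closed point $x\in X_L$ with residue field $E$, we define
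\begin{equation}\label{eq:phi}
\phi_A(x):=\sum_wN_{\kappa(w)/F}\,\partial_w\big(\{\varpi\}\alpha(x)\big)\in\K_m(F).
\end{equation}
Here $w$ runs through those extensions to $E$ of the valuation of $A$ at which $x$ is small. We extend $\phi_A$ linearly to zero-cycles.

By (K1), replacing $E$ by a finite extension $E'$ multiplies the right hand side of \eqref{eq:phi} by $[E':E]$. Moreover, $\phi_A(\zeta)=\phi_{\widehat A}(\zeta_{\widehat L})$ for every zero-cycle $\zeta$, because $E\otimes_L\widehat L$ is the product of the completions of $E$.

We now study $\phi$ in families. Let $A$ be complete, and let $\mathcal D$ be an integral smooth curve over $A$, with generic fibre $D$ and integral special fibre $D_0$. Let $O$ be the local ring of $\mathcal D$ at the generic point of $D_0$. For a zero-cycle $\zeta$ on $X_{L(D)}$ and a section $\sigma\in\mathcal D(A)$, let $\zeta|_\sigma$ be the zero-cycle on $X_L$ obtained by intersecting the closure of $\zeta$ in $D\times_KX$ with the fibre over $\sigma$.

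\begin{lemma}\label{lem:curve}
Put $a=\phi_O(\zeta)\in\K_m(F(D_0))$, and let $p\in D_0$ be a closed point.
\begin{enumerate}
\item We have $\partial_pa=0$.
\item If $\sigma$ is a section through $p$ with local equation $\tau$ at $p$, then
$$
\phi_A(\zeta|_\sigma)=\partial_p(\{\overline\tau\}a).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\zeta$ is a closed point. Let $E$ be its residue field, $C$ the normalization of $D$ in $E$, and $\gamma:C\to X_L$ the induced morphism. Then
$$
\zeta|_\sigma=\sum_{c\in C\text{ above }\sigma}\ord_c(\tau)\,\gamma_*[c].
$$
If $\zeta$ does not lie in $U$, then $\gamma(C)$ misses $U$ and all terms in the lemma vanish. Otherwise, the $g_j$ are rational functions on $C$. A point of $C$ at which all of them are regular maps to $U$, since they generate $\mathcal O(U)$ and $X$ is separated.

Normalize $\mathcal D$ in $E$, take the closure of the graph of the rational map $(g_1,\dots,g_l)$ to $(\PP^1)^l$, and normalize again. This gives a normal scheme $\mathcal C$ with generic fibre $C$, on which each $g_j$ is a morphism to $\PP^1$. The map $\rho:\mathcal C\to\mathcal D$ is proper, and it is finite over the generic point of $D_0$. Let $Z$ be the common zero locus of the $g_j$ in the special fibre of $\mathcal C$.

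Put $\xi=\beta\{\varpi\}\alpha(\zeta)$, where $\beta=1$ in case (1) and $\beta=\{\tau\}$ in case (2). We apply (K3) to $\xi$ at every closed point $q\in Z\cap\rho^{-1}(p)$, take norms to $\kappa(p)$, and add up. The result is zero. We sort its terms according to the prime divisor $V\ni q$.

\emph{$V$ is vertical and not contained in $Z$.} The $g_j$ are regular at $q$, hence at the generic point of $V$, and they do not all vanish on $V$. So $\zeta$ is bounded but not small at the valuation of $V$. As $\alpha$ is isolated, $\partial_V\xi=0$.

\emph{$V\subset Z$ and $\rho(V)=\{p\}$.} Then $V$ is a proper curve over $\kappa(p)$, and all of its closed points occur in the sum. It contributes zero by (K2).

\emph{$V\subset Z$ and $V$ dominates $D_0$.} These divisors correspond to the extensions to $E$ of the valuation of $O$ at which $\zeta$ is small. All points of $V$ above $p$ occur in the sum, and $\tau$ is a unit in $O$. By (K1) and the projection formula, the total contribution is $\partial_pa$ in case (1) and $\partial_p(\{\overline\tau\}a)$ in case (2).

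\emph{$V$ is the closure of a closed point $c\in C$.} The $g_j$ are regular at $c$, so $\gamma(c)\in U$, and $\varpi,b_1,\dots,b_m$ are units at $c$. In case (1) this gives $\partial_V\xi=0$. In case (2) it gives $\partial_V\xi=\ord_c(\tau)\{\varpi\}\alpha(\gamma(c))$, which vanishes unless $c$ lies above $\sigma$. If $c$ lies above $\sigma$, then $V$ is finite over the complete ring $A$. Its unique closed point lies above $p$, and it belongs to $Z$ exactly when $\gamma(c)$ is small. So the total contribution in case (2) is $\phi_A(\zeta|_\sigma)$.

Adding the four contributions proves both statements.
\end{proof}

\begin{corollary}\label{cor:chow}
The map $\phi_A$ induces a homomorphism $\CH_0(X_L)\to\K_m(F)$.
\end{corollary}

\begin{proof}
We may assume that $A$ is complete. Take $\mathcal D=\PP^1_A$ in Lemma \ref{lem:curve}. By (1) and (K2), the class $a$ lies in $\K_m(F)$. By (2), $\phi_A(\zeta|_0)=a=\phi_A(\zeta|_\infty)$. The cycles $\zeta|_0-\zeta|_\infty$ generate rational equivalence \cite[\S 1.6]{Ful}.
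\end{proof}

\section{Symbols obstruct good reduction}

We keep $R$, $X$ and the isolated symbol $\alpha$ of the previous section. Let $A'$ be a complete discrete valuation ring dominating $R$, with residue field $F'$. Let $A$ be the completion of the local ring of $\A^1_{A'}=\Spec A'[z]$ at the generic point of its special fibre. Its residue field is $F'(z)$, and we denote its fraction field by $L$.

\begin{theorem}\label{thm:criterion}
Assume that there is a point $x\in X(L)$, lying over the generic point of $X$, such that $\phi_A(x)\in\K_m(F'(z))$ has nonzero residue at $z=0$. Then
\begin{enumerate}
\item $X$ has no decomposition of the diagonal;
\item $X$ is not a retract of any $K$-variety with good reduction over $R$.
\end{enumerate}
\end{theorem}

In the criterion of \cite[Theorem 4.1]{Sch19b}, the obstruction is carried by the family with good reduction, and the degenerating family has a trivial limit. Here the degenerating family carries the obstruction, which is why nothing has to be assumed about the other one. The theorem rests on the following proposition.

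\begin{proposition}\label{prop:good}
Let $\mathcal Y$ be a smooth projective $R$-scheme with integral generic fibre $Y$, and let $\Gamma\in\CH_{\dim Y}(Y\times_KX)$. For every $y\in Y(L)$, the class $\psi(y):=\phi_A(\Gamma_*[y])$ has zero residue at $z=0$.
\end{proposition}

\begin{proof}
We have $Y(L)=\mathcal Y(A)$ by properness. We first show that $\psi(y)$ depends only on the reduction $\overline y$, and then choose a convenient lift of $\overline y$.

\emph{Step 1.} Let $y,y'\in\mathcal Y(A)$ have the same reduction. Choose an open subset $\mathcal V\subset\mathcal Y$ containing the image of this reduction, together with an \'etale map $\chi:\mathcal V\to\A^e_R$. Let $\varpi_A$ be a uniformizer of $A$. Pull $\chi$ back along
$$
\A^1_A\to\A^e_R,\qquad \tau\mapsto\chi(y)+\tau\cdot\frac{\chi(y')-\chi(y)}{\varpi_A}.
$$
We obtain a smooth curve over $A$ with a morphism $h$ to $\mathcal Y$. It has two sections $\sigma$ and $\sigma'$ through the same closed point $p$, with local equations $\tau$ and $\tau-\varpi_A$, such that $h(\sigma)=y$ and $h(\sigma')=y'$. Let $\mathcal D$ be an integral open neighbourhood of $p$ with integral special fibre.

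Represent the pullback of $\Gamma$ to $D\times_KX$ by a cycle, and let $\zeta$ be its generic fibre over $D$. By the functoriality of Gysin pullbacks \cite[Chapter 6]{Ful}, the cycles $\zeta|_\sigma$ and $\zeta|_{\sigma'}$ represent $\Gamma_*[y]$ and $\Gamma_*[y']$. The two local equations have the same reduction, so Lemma \ref{lem:curve}(2) gives $\psi(y)=\psi(y')$.

\emph{Step 2.} By properness, $\overline y$ extends to a morphism $\Spec F'[z]_{(z)}\to\mathcal Y$. Choose an \'etale chart $\chi:\mathcal V\to\A^e_R$ containing the image of its closed point. Lifting coordinates, we extend $\chi(\overline y)$ to a morphism $\mathcal W\to\A^e_R$, where $\mathcal W\subset\A^1_{A'}$ is an open neighbourhood of the origin of the special fibre.

The scheme $\mathcal V\times_{\A^e_R}\mathcal W$ is \'etale over $\mathcal W$, and $\overline y$ defines a section of it over a neighbourhood of the origin in $\A^1_{F'}$. A section of an \'etale morphism is an open immersion. Hence there is an integral open subscheme $\mathcal D$ whose special fibre $D_0$ is the image of this section.

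The local ring $O$ of $\mathcal D$ at the generic point of $D_0$ has completion $A$. So the projection $\mathcal D\to\mathcal Y$ gives a point $y'\in\mathcal Y(A)$ which has reduction $\overline y$ and is defined over the function field of $\mathcal D$. Therefore $\psi(y')=\phi_O(\zeta)$ for a zero-cycle $\zeta$ over that function field. By Lemma \ref{lem:curve}(1), applied over $A'$, this class has zero residue at $z=0$. By Step 1, it equals $\psi(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
A decomposition of the diagonal gives $[x]=[\zeta_L]$ in $\CH_0(X_L)$ for a zero-cycle $\zeta$ on $X$. By Corollary \ref{cor:chow}, $\phi_A(x)=\phi_A(\zeta_L)$. This class has zero residue at $z=0$ by Lemma \ref{lem:curve}(1) for $\mathcal D=\A^1_{A'}$, a contradiction.

Suppose that $i:X\dashrightarrow Y$ and $r:Y\dashrightarrow X$ exhibit $X$ as a retract of a variety with good reduction. Since $x$ lies over the generic point, $y=i(x)\in Y(L)$ is defined and lies in the domain of $r$. If $\Gamma$ is the closure of the graph of $r$, then $\Gamma_*[y]=[x]$. This contradicts Proposition \ref{prop:good}.
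\end{proof}

\section{Applications to hypersurfaces}

The results of the introduction are consequences of the following local statement.

\begin{theorem}\label{thm:local}
For $d\geq 4$ and $n\geq 2$, there are an integer $c\geq 1$ and a form $\Phi_t$ of degree $d$ in $n+2$ variables, with coefficients in $\Z[t]$ of degree at most $c$, which have the following property.

Let $R$ be a discrete valuation ring with fraction field $K$, and let $t$ be a nonzero element of its maximal ideal. Let $X\subset\PP^{n+1}_K$ be a smooth hypersurface defined by a form over $R$ which is congruent to $\Phi_t$ modulo $t^c$. Then $X$ has no decomposition of the diagonal, and it is not a retract of any variety with good reduction over $R$.
\end{theorem}

The hypothesis is preserved when $R$ is replaced by a discrete valuation ring dominating it, so the conclusion holds over all such extensions too.

\begin{proof}
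\emph{Step 1: the equation.} Write $n+1=3m-3+e$ with $m\geq 2$ and $e\in\{0,1,2\}$. Put
$$
C=2m+3,\qquad M=C(d+1)m+2.
$$
We name the coordinates of $\A^{n+1}$
$$
z_1,\dots,z_m,\qquad x_2,\dots,x_m,\qquad y_3,\dots,y_m,\qquad u_i\quad(2m-3<i\leq 2m-3+e),
$$
and we set $x_0=1$, $x_1=z_1$ and $y_2=z_2$. Define polynomials of degree at most two by
\begin{align*}
q_{2j-3}&=x_j-x_{j-1}z_j,& q'_{2j-3}&=x_jx_{j-2}-x_{j-1}y_j&&(2\leq j\leq m),\\
q_{2j-4}&=y_j-x_{j-2}z_j,& q'_{2j-4}&=y_jz_{j-1}-x_{j-1}z_j&&(3\leq j\leq m).
\end{align*}
With $q_0=0$, they satisfy
\begin{equation}\label{eq:syz}
q'_{2j-3}=x_{j-2}\,q_{2j-3}-x_{j-1}\,q_{2j-4},\qquad q'_{2j-4}=z_{j-1}\,q_{2j-4}-z_j\,q_{2j-5}.
\end{equation}
For indices between $1$ and $2m-1$, put $\lambda_{2j+1}=x_j$ and $\lambda_{2j}=z_{j+1}$. Then \eqref{eq:syz} says that $q_i'=\lambda_iq_i-\ell_iq_{i-1}$, where $\ell_i$ is one of the coordinates.

Put $a_i=(2m-2-i)M$ for $1\leq i\leq 2m-3$, and consider the quartic polynomial
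$$
f=\sum_{i=1}^{2m-3}t^{-2a_i}q_iq_i'+\sum_{i>2m-3}\lambda_iu_i^2+x_m(1+z_1+\dots+z_m+x_m)^2-t^{-a_1-1}x_mq_1 .
$$
Let $\Phi_t$ be the homogenization in degree $d$ of $t^{2a_1}f$, and let $c=2a_1+M$. On $\A^{n+1}$, the hypersurface $X$ then has an equation $f+t^Mh_0=0$, where $h_0$ has coefficients in $R$ and degree at most $d$.

\emph{Step 2: a change of coordinates.} Put $u_i=t^{-a_i}q_i$ for $1\leq i\leq 2m-3$. We can solve recursively for the $x_j$ and $y_j$, so the $z_i$ and $u_i$ form a system of coordinates on $\A^{n+1}_K$. Each old coordinate is a polynomial of degree at most $m$ in the new ones, with coefficients in $R$, and
$$
x_j\equiv z_1\cdots z_j\pmod{t^M}.
$$
Hence $\lambda_i\equiv z_{I_i}$ modulo $t^M$, where $I_{2j+1}=\{1,\dots,j\}$ and $I_{2j}=\{j+1\}$. The sets $I_1=\emptyset,I_2,\dots,I_{2m-1}$ and $\{1,\dots,m\}$ are pairwise distinct. As $a_{i-1}=a_i+M$, we also have
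$$
t^{-2a_i}q_iq_i'=\lambda_iu_i^2-t^M\ell_iu_iu_{i-1},
$$
where $u_0=0$. Put $P=z_1\cdots z_m$ and $G=1+z_1+\dots+z_m+P$. The equation of $X$ becomes
\begin{equation}\label{eq:model}
\sum_iz_{I_i}u_i^2+PG^2=t^{-1}Pu_1+t^{M-1}h,
\end{equation}
where $h\in R[z,u]$ has degree at most $dm$.

\emph{Step 3: the symbol is isolated.} Let $U\subset X\cap\A^{n+1}$ be the open subset where $P\neq 0$. We take the generators $t^Cz_i$, $t^Cz_i^{-1}$, $t^Cu_i$ of $\mathcal O(U)$ and the symbol
$$
\alpha=\{-z_1,\dots,-z_m\}.
$$
Let $x\in X(E)$ be bounded at $w$, and assume that $\alpha(x)\neq 0$ in $\K_m(E,w)$. We must show that $x$ is small. Rescale $w$ so that $w(t)=1$, and evaluate all functions at $x$.

Let $\mu$ be the valuation of the left hand side of \eqref{eq:model}, and let $\nu=w(G)$. Lemma \ref{lem:pfister} applies to both of these sums and gives
\begin{equation}\label{eq:min}
\mu=\min\big(w(z_{I_i}u_i^2),\,w(P)+2\nu\big),\qquad \nu=\min\big(0,\,w(z_i),\,w(P)\big),
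\end{equation}
where the minima run over all $i$. Since $x$ is bounded, $\mu\leq w(P)\leq Cm$, while
$$
w(t^{M-1}h)\geq M-1-Cdm>Cm.
$$
So \eqref{eq:model} shows that $\mu=w(P)+w(u_1)-1$. As $I_1=\emptyset$, we have $2w(u_1)\geq\mu$, and therefore $\mu\geq 2w(P)-2$. Together with $\mu\leq w(P)+2\nu$, this gives
$$
w(P)-2\nu\leq 2.
$$
From $\nu\leq 0$ we get $w(P)\leq 2$, and from $\nu\leq w(P)$ we get $\nu\geq-2$. Thus $w(z_i)\geq -2$ for all $i$, and $w(P)\geq-2$. Dividing $P$ by the remaining variables, we find $w(z_i)\leq 2m$ and $w(z_I)\leq 2m+2$ for all $i$ and $I$. Finally $\mu\geq-6$, so \eqref{eq:min} gives $w(u_i)\geq-m-4$. Both $2m$ and $m+4$ are less than $C$, so $x$ is small.

\emph{Step 4: a ramified value.} Let $A'$ be the completion of the localization at $(\varpi)$ of the polynomial ring over $R$ in $z_1,\dots,z_{m-1}$ and the $u_i$ with $i\geq 2$. Form $A$ as in Theorem \ref{thm:criterion}, with $z=z_m$. Then $\varpi$ is a uniformizer of $A$.

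Multiplied by $t$, equation \eqref{eq:model} is a polynomial equation for $u_1$ over $A$ which reduces to $Pu_1=0$. Since $P$ is a unit, Hensel's lemma gives a solution $u_1\in A$. The resulting point $x\in X(L)$ is small. It lies over the generic point of $X$, because $n$ of its coordinates are algebraically independent over $K$. We have
$$
\phi_A(x)=\{-z_1,\dots,-z_m\}\in\K_m(F'(z_m)).
$$
Taking residues successively along $z_m,z_{m-1},\dots,z_1$ sends this class to $1\in\Z/2$. In particular, its residue at $z_m=0$ is nonzero, and Theorem \ref{thm:criterion} applies.
\end{proof}

Let $\Lambda$ be $\Z$ or $\F_p[s]$. For a prime element $\pi\in\Lambda$, let $\mathcal H_\pi$ be the set of hypersurfaces, smooth over the fraction field of $\Lambda$, which are defined by forms over $\Lambda$ congruent to $\Phi_\pi$ modulo $\pi^c$. This set is Zariski dense among all hypersurfaces of degree $d$, because $\Lambda$ is infinite.

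\begin{corollary}\label{cor:primes}
Let $\Omega\supset\Lambda$ be an algebraically closed field. No member of $\mathcal H_\pi$ has a decomposition of the diagonal over $\Omega$. For every variety $Y$ over $\Omega$, there are only finitely many primes $(\pi)$ for which a member of $\mathcal H_\pi$ is stably birational to $Y$ over $\Omega$.
\end{corollary}

\begin{proof}
We use the following fact \cite[Tag 00PH]{Stacks}. If $B$ is a Noetherian local domain which is not a field, then every finitely generated extension of its fraction field is the fraction field of a discrete valuation ring dominating $B$.

A decomposition of the diagonal over $\Omega$ is defined over a finitely generated subfield. Applying the fact to $\Lambda_{(\pi)}$, we see that this contradicts Theorem \ref{thm:local}.

If $Y$ is not stably birational to any smooth projective variety, there is nothing more to prove. So we may assume that $Y$ is smooth and projective. It extends to a smooth projective scheme over a finitely generated $\Lambda$-algebra $B\subset\Omega$. By Chevalley's theorem, all but finitely many primes $(\pi)$ lie below a prime $\mathfrak p$ of $B$.

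Suppose that, for such a $\pi$, some $X\in\mathcal H_\pi$ is stably birational to $Y$. Then $X$ is a retract of some $Y\times\PP^e$ over a finitely generated field $K\subset\Omega$ containing $B$. Choose a discrete valuation ring $R$ with fraction field $K$ which dominates $B_{\mathfrak p}$. The variety $Y\times\PP^e$ has good reduction over $R$, which contradicts Theorem \ref{thm:local} with $t=\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The field $k$ contains a copy $\Lambda$ of $\Z$ or $\F_p[s]$, and $\Lambda$ has infinitely many primes. By Corollary \ref{cor:primes}, we may take the set $\mathcal H_\pi$ for almost any $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
Enumerate the proper closed subsets $Z_1,Z_2,\dots$ of $|\mathcal O_{\PP^{n+1}}(d)|$ which are defined over the countable field $k$. Given $X_1,\dots,X_{i-1}$, Corollary \ref{cor:primes} provides a prime $\pi$ such that no member of $\mathcal H_\pi$ is stably birational to one of them over $\overline k$. Choose $X_i\in\mathcal H_\pi$ outside $Z_i$. This sequence has the required properties.

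For the second statement, let $\delta$ be the degree of the discriminant of forms of degree $d$. For each prime number $p$, there is a form $h$ with coefficients in $\{0,\dots,\delta\}$ such that $\Phi_p+p^ch$ has nonzero discriminant. Call the resulting hypersurface $X_p$. Its coefficients are $O(p^c)$, so they are bounded by $H$ for $\gg H^{1/c}/\log H$ primes $p$.

If $X_p$ and $X_{p'}$ are stably birational over $\overline\Q$, then Theorem \ref{thm:local} shows that $X_p$ does not have good reduction at $p'$. So $p'$ divides the discriminant of $X_p$. This is a nonzero integer of size $O(H^\delta)$, and it has $O(\log H)$ prime factors. Hence we obtain $\gg H^{1/c}/(\log H)^2$ stable birational types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vg}]
By Theorem \ref{thm:main}, some smooth hypersurface of degree $d$ over $k$ has no decomposition of the diagonal. Decompositions of the diagonal specialize \cite{Voi15,CTP}, so a very general hypersurface $X$ has none either. Let $Y$ be a fixed variety, which we may again assume to be smooth and projective. If $Y$ has a decomposition of the diagonal, it cannot be stably birational to $X$. If it has none, we apply \cite[Theorem 1.1]{Sch19b}, recalled in the introduction.
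\end{proof}

The obstruction only depends on a small region of $X$, so the ambient space plays little role. The next result applies, for instance, to complete intersections in which one equation has degree at least four.

\begin{theorem}\label{thm:ambient}
Let $k$, $\Omega$, $d$, $n$ and $Y$ be as in Theorem \ref{thm:main}. Let $W\subset\PP^r_k$ be a smooth projective variety of dimension $n+1$ with a $k$-point. Then there is a Zariski dense set of forms of degree $d$ over $k$ which cut out a smooth divisor $X\subset W$ such that $X_\Omega$ is not stably birational to $Y$ and has no decomposition of the diagonal.
\end{theorem}

\begin{proof}
We may assume that $Y$ is smooth and projective. Choose affine coordinates $\xi_1,\dots,\xi_{n+1},\eta_1,\dots,\eta_{r-n-1}$ centred at the $k$-point, such that the tangent space of $W$ is $\{\eta=0\}$. There are polynomials $Q_j$ vanishing to order at least two at the origin, and a polynomial $D$ with $D(0)=1$, such that the equations $\eta_j=Q_j$ hold on $W$ and define it on $\{D\neq 0\}$.

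Choose $\Lambda\subset k$, $B$, $\pi$ and $\mathfrak p$ as in the proof of Corollary \ref{cor:primes}, with $B$ so large that $W$, $D$ and the $Q_j$ are defined over it. Put $t=\pi$, and fix an integer $b>Cm\max_j\deg Q_j$ with $b\geq 1$. After rescaling all coordinates by $t^b$, we may assume that the coefficients of the $Q_j$ and of $D-1$ lie in $t^bB$.

Identify the $\xi_i$ with the coordinates of Step 1 in the proof of Theorem \ref{thm:local}. Consider the homogenizations in degree $d$ of $f(\xi)+t^Mh_0(\xi,\eta)$, where $h_0$ has degree at most $d$ and coefficients in $\Lambda$. By Bertini's theorem, those which cut out a smooth geometrically integral divisor $X$ are Zariski dense.

Let $R$ be a discrete valuation ring dominating $B_{\mathfrak p}$. Equation \eqref{eq:model} holds on $X$, where now $h\in R[z,u,\eta]$ has degree at most $dm$. In Step 3, we add the functions $t^C\eta_j$ to the generators. At a bounded point we have
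$$
w(\eta_j)=w(Q_j)\geq b-Cm\deg Q_j>0,
$$
and the other estimates are unchanged. So $\alpha$ is isolated. In Step 4, we solve for $u_1$ and the $\eta_j$ together. The system reduces to $Pu_1=0$ and $\eta=0$, so Hensel's lemma applies. The solution lies on $W$, because $D$ is a unit at it. Thus Theorem \ref{thm:criterion} applies over every such $R$, and we conclude as in Corollary \ref{cor:primes}.
\end{proof}

\section{Questions}\label{sec:questions}

Theorem \ref{thm:main} is false for hyperplanes, quadrics and cubic surfaces, since these are geometrically rational. For $n\geq 2$, the only degree it leaves open is therefore three.

\begin{question}
Does Theorem \ref{thm:main} hold for cubics of dimension $n\geq 3$?
\end{question}

A positive answer would imply that very general cubics are stably irrational. This is known for complex cubic threefolds \cite{EFS}, and it is open in higher dimensions. Our construction uses products of two quadrics and does not reach this case.

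The fields excluded from Theorem \ref{thm:main} are exactly those without a nontrivial valuation, so no degeneration argument is available over them.

\begin{question}
Do the smooth Fano hypersurfaces of given degree $d\geq 4$ and dimension over $\overline\F_p$ have infinitely many stable birational types?
\end{question}

Over $\Q$ we obtain a set of positive density, but the congruence conditions which define it are very restrictive.

\begin{question}
Let $d\geq 4$ and $n\geq 2$. Does every stable birational type over $\overline\Q$ have density zero among the hypersurfaces of degree $d$ in $\PP^{n+1}_\Q$, ordered by height?
\end{question}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CTO89]{CTO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

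\bibitem[CTP16]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 371--397.

\bibitem[EFS25]{EFS} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[EKM08]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. \textbf{56}, 2008.

\bibitem[EL72]{EL} R. Elman and T. Y. Lam, \emph{Pfister forms and K-theory of fields}, J. Algebra \textbf{23} (1972), 181--213.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GS06]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Hot26]{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

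\bibitem[Kat86]{Kat} K. Kato, \emph{Milnor K-theory and the Chow group of zero cycles}, Contemp. Math. \textbf{55} (1986), Part I, 241--253.

\bibitem[Sch19a]{Sch19a} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Sch19b]{Sch19b} S. Schreieder, \emph{Variation of stable birational types in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019), Article 20.

\bibitem[Sch21]{Sch21} S. Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Shi19]{Shi} E. Shinder, \emph{Variation of stable birational types of hypersurfaces}, with an appendix by C. Voisin, arXiv:1903.02111.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tot16]{Tot} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

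\bibitem[Voi15]{Voi15} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem[Voi26]{Voi26} C. Voisin, \emph{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

\end{thebibliography}

\end{document}
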